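\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Spectral shift of order $3/2$ and a positive trace identity for Schr\"odinger operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Schr\"odinger operator on $\R^d$ with a bounded compactly supported potential, we prove a trace identity at every positive energy. It expresses the Abel transform of the difference between the first Born term and Krein's spectral shift function as a sum of two nonnegative quantities. One is built from corner determinants of the scattering matrix, the other from Faddeev's exceptional points. This extends the first Buslaev--Faddeev--Zakharov identity, together with its sign, to all dimensions. We deduce that every bounded square-integrable potential has a positive spectral shift measure of order $3/2$. The first Born approximation is therefore a sharp one-sided bound for the spectral shift in the Abel mean, and the scattering amplitude satisfies a nonlinear Bessel inequality. The order $3/2$ is optimal for $d=1$ and cannot be lowered to $1$ for $d=2$.
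\end{abstract}

\section{Introduction}

Spectral shift theory describes how traces of functions of a self-adjoint operator respond to a perturbation. We consider $H_0=-\Delta$ and $H=H_0+V$ in $L^2(\R^d)$, where $d\ge1$ and $V$ is always real and bounded. If $V$ has compact support, Krein's spectral shift function $\xi$ is defined by
\begin{equation}\label{krein}
\Tr\big(f(H)-f(H_0)\big)=\int_\R f'(\lambda)\xi(\lambda)\,d\lambda
\end{equation}
and by $\xi=0$ near $-\infty$. Its first Born approximation is
$$\xi_B(\lambda)=\frac{\lambda^{d/2-1}1_{(0,\infty)}(\lambda)}{(4\pi)^{d/2}\,\Gamma(d/2)}\int_{\R^d}V\,dx .$$
For slowly decaying $V$ one subtracts further Taylor terms in \eqref{krein}, following Koplienko \cite{Kop}. The first remainder of this kind is
$$R_{2,f}(V)=f(H)-f(H_0)-\frac{d}{d\epsilon}f(H_0+\epsilon V)\Big|_{\epsilon=0}.$$

Van Nuland and Skripka \cite{vNS23} constructed spectral shift functions of orders $2n-1$ and $2n$ for all bounded perturbations with resolvent difference in the Schatten class $\Sc^n$, $n\ge2$. This covers $V\in L^2\cap L^\infty$ when $n>d/4$. They suggested studying the connection of these functions with perturbation determinants. We use a directional perturbation determinant to find out what the second-order spectral shift measures in terms of scattering. The answer has a sign that general operator theory does not predict.

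\paragraph{Main results and applications.}
Let $V$ have compact support, and fix $\mu>0$ and $\gamma\in\Sph^{d-1}$. Let $S(\lambda)$ be the scattering matrix, acting in $L^2(\Sph^{d-1})$. For $s>0$, let $\Pi_s$ be multiplication by the indicator of the cap $\{\omega:\ \omega\cdot\gamma>s/\sqrt{\mu+s^2}\}$, and put
$$\cE(s)=-\log\big|\det\big(\Pi_sS(\mu+s^2)\Pi_s\big)\big|,$$
with the determinant taken on the range of $\Pi_s$. Since $S$ is unitary, $\cE\ge0$.

For $s$ in the upper half-plane $\C_+$, let $G(s)$ be convolution with Faddeev's Green function
\begin{equation}\label{faddeev}
e^{isx\cdot\gamma}\int_{\R^d}\frac{e^{ip\cdot x}}{|p|^2+2s\,p\cdot\gamma-\mu}\,\frac{dp}{(2\pi)^d},
\end{equation}
compressed to a cube containing the support of $V$. A point $s\in\C_+$ is \emph{exceptional} if $I+VG(s)$ is not invertible. Its multiplicity is its order as a zero of the determinant $D_\Lambda$ in \eqref{dets} below.

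\begin{thm}\label{main}
Let $V$ have compact support, and let $\mu>0$ and $\gamma\in\Sph^{d-1}$. There are finitely many exceptional points $s_j$, and, with multiplicities counted,
\begin{equation}\label{sumrule}
\int_{-\infty}^{\mu}\frac{\xi_B(\lambda)-\xi(\lambda)}{\sqrt{\mu-\lambda}}\,d\lambda
=2\sum_j\Im s_j+\frac2\pi\int_0^\infty\cE(s)\,ds .
\end{equation}
If $d\ge2$ and $V\ne0$, both sides are strictly positive.
\end{thm}

In particular, for every compactly supported $V$, of any size and sign, and every $\mu>0$,
\begin{equation}\label{born}
\int_{-\infty}^{\mu}\frac{\xi(\lambda)}{\sqrt{\mu-\lambda}}\,d\lambda\le
\frac{\mu^{(d-1)/2}}{2(4\pi)^{(d-1)/2}\,\Gamma(\frac{d+1}2)}\int_{\R^d}V\,dx .
\end{equation}
The two sides agree to first order in the coupling constant, so the constant is sharp. For $d\ge2$, equality at a single energy forces $V=0$.

Positivity lets us pass to potentials that are not integrable. Define
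$$\cD^{3/2}f(\mu)=\frac1{\sqrt\pi}\int_\mu^\infty\frac{f''(\lambda)}{\sqrt{\lambda-\mu}}\,d\lambda,\qquad \phi(x)=e^{-x}-1+x,\qquad V_r=V1_{\{|x|<r\}}.$$

\begin{thm}\label{main2}
Let $V\in L^2\cap L^\infty(\R^d)$. There is a unique positive Radon measure $\sigma$, supported in $[-\|V\|_\infty,\infty)$, such that
\begin{equation}\label{tf}
\lim_{r\to\infty}\Tr R_{2,f}(V_r)=\int_\R\cD^{3/2}f\,d\sigma\qquad(f\in C_c^\infty(\R)).
\end{equation}
If $d\le3$ or $V$ has compact support, then $R_{2,f}(V)$ is trace class and its trace equals \eqref{tf}. Moreover,
\begin{gather}
\int e^{-t\mu}\,d\sigma(\mu)\le(4\pi)^{-d/2}t^{-(d+3)/2}\int_{\R^d}\phi(tV)\,dx\qquad(t>0),\label{laplace}\\
\lim_{\mu\to\infty}\mu^{-(d-1)/2}\sigma\big((-\infty,\mu]\big)=\frac{\|V\|_2^2}{2(4\pi)^{d/2}\,\Gamma(\frac{d+1}2)} .\label{planch}
\end{gather}
If $V$ has compact support, $\sigma$ has a density, which on $(0,\infty)$ equals $\pi^{-1/2}$ times either side of \eqref{sumrule}.
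\end{thm}

By Fubini's theorem, \eqref{tf} equals $\int f''\eta_2$ with
$$\eta_2(\lambda)=\pi^{-1/2}\int_{\mu<\lambda}(\lambda-\mu)^{-1/2}\,d\sigma(\mu).$$
So Koplienko's function $\eta_2$ is nonnegative, and it stays nonnegative after half a differentiation. The next corollary bounds scattering data without reference to the size of the support of $V$.

\begin{cor}\label{bessel}
Let $d\ge2$, let $V$ have compact support, and let $a_\lambda(\omega',\omega)$ be the kernel of $S(\lambda)-I$. For all $t>0$ and $\gamma\in\Sph^{d-1}$, both
$$\int_0^\infty e^{-t\lambda}\sqrt\lambda\iint|\omega-\omega'|\,|a_\lambda(\omega',\omega)|^2\,d\omega\,d\omega'\,d\lambda
\quad\text{and}\quad\int_0^\infty e^{-t\mu}\sum_j\Im s_j(\mu)\,d\mu$$
are at most $c_d\,t^{(1-d)/2}e^{t\|V_-\|_\infty}\|V\|_2^2$, where $V_-=\max(-V,0)$ and $c_d$ depends only on $d$.
\end{cor}

In Section \ref{sharp} we show that the order $3/2$ is optimal for $d=1$, and that the pointwise version $\xi\le\xi_B$ of \eqref{born} is false for $d=2$. We do not know whether the pointwise version holds for $d\ge3$. Nor do we know whether $\sigma$ has a density for every $V\in L^2\cap L^\infty$.

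\paragraph{Novelty of the method.}
In one dimension the sign in the trace identity comes from the fact that the transmission coefficient has modulus at most one. The usual regularized determinant of $I+V(H_0-z)^{-1}$ provides no such bound in higher dimensions. We divide Faddeev's determinant by it, along the curve $z=\mu+s^2$. On the real axis the quotient is a corner determinant of $S$, so its modulus is at most one. However, it is not analytic in $\C_+$: it has poles at the eigenvalues and a jump along the segment that corresponds to $0<z<\mu$.

The main point is that a continuous Blaschke product with density $\xi$ removes all these singularities at once. What remains is a bounded analytic function, and \eqref{sumrule} is its Poisson--Jensen formula at infinity. The argument needs no information about the threshold $z=0$.

\paragraph{Comparison with earlier work.}
Higher-order spectral shift functions were constructed in \cite{Kop,PSS} for Schatten class perturbations and in \cite{vNS22,vNS23,CNP} under relative conditions. Pradhan and Skripka \cite{PS25,PS26} proved that those of even order are nonnegative; see \cite{Hei} for the corresponding matrix theorem. In second order, this says that the remainder has nonnegative trace for convex $f$. For general pairs of operators convexity is necessary, as $1\times1$ matrices show. Inequality \eqref{born} is the same statement for the nonconvex function $f(\lambda)=(\mu-\lambda)_+^{1/2}$. The convex case $(\mu-\lambda)_+$ is the subject of the positive density Lieb--Thirring inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}.

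For $d=1$, the limit $\mu\to0$ of \eqref{sumrule} is the first trace identity of Buslaev, Faddeev and Zakharov \cite{BF,ZF}. The limit of \eqref{born} is the eigenvalue bound of Glaser, Grosse and Martin \cite{GGM}, and \eqref{planch} is the sum rule used by Deift and Killip \cite{DK}. Laptev and Weidl \cite{LW} extended these identities to matrix potentials, and we borrow their view of the transverse variables as channels. Multidimensional identities based on the usual regularized determinant can be found in \cite{Yaf07,IK} and the references there; they do not yield an inequality like \eqref{born}. Laptev, Naboko and Safronov \cite{LNS} obtained a Szeg\H o-type inequality involving a single channel.

The Green function \eqref{faddeev} and its connection with triangular factorizations of $S$ are due to Faddeev \cite{Fad}. Its determinant and exceptional points are studied in \cite{New,HN}, and Lemma \ref{boundary} is a form of that connection. To our knowledge, Theorems \ref{main} and \ref{main2} are new for $d\ge2$. They apply only to Schr\"odinger operators, but in that setting they provide
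\begin{enumerate}[(i)]
\item an explicit formula for the second-order spectral shift with nonnegative terms;
\item positivity at an order below $2$, for all $V\in L^2\cap L^\infty$ and all $d$;
\item bounds on scattering data in terms of $\|V\|_2$ and $\|V_-\|_\infty$ alone.
\end{enumerate}

\section{Preliminaries}

In Sections 2--4, $V$ is supported in a cube $Q$ with one edge parallel to $\gamma$. We write $x=(x_1,x')$ with $x_1=x\cdot\gamma$, and $p=(p_1,p')$. Let $R_0(z)$ and $R(z)$ be the resolvents of $H_0$ and $H$, and let $r_0(z)$ be the compression of $R_0(z)$ to $L^2(Q)$. We put
$$W(z)=(I+Vr_0(z))^{-1}V,\qquad\text{so that}\qquad R(z)-R_0(z)=-R_0(z)W(z)R_0(z).$$
The norm of $\Sc^p$ is $\|\cdot\|_p$.

\paragraph{Schatten classes.} By \cite[Chapter 4]{SimTI},
\begin{equation}\label{schatten}
1_Q(H_0+1)^{-\alpha}\in\Sc^p\qquad\text{if }p\ge1\text{ and }p>d/(2\alpha).
\end{equation}

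\paragraph{Krein's function.} We use the following facts from \cite[Section 3]{Yaf07}. Fix an integer $m>d/2$. The function $\xi$ vanishes below $-\|V\|_\infty$, is nonpositive on $(-\infty,0)$, and is integrable with weight $(1+|\lambda|)^{-m-1}$. Formula \eqref{krein} holds, with a trace class difference, for $f\in C_c^\infty(\R)$, for $f(\lambda)=e^{-t\lambda}$ with $t>0$, and for $f(\lambda)=(\lambda-z)^{-m}$ with $z$ outside the spectrum.

\paragraph{Stationary scattering.} The following facts are standard; see \cite{Yaf10}. The operator $r_0(z)$ has continuous boundary values on both sides of $(0,\infty)$, and $I+Vr_0(\lambda\pm i0)$ is invertible there. We have
\begin{equation}\label{agmon}
\|r_0(z)\|\le C|z|^{-1/2}\qquad(|z|\ge1).
\end{equation}
Define $\Gamma_\lambda:L^2(Q)\to L^2(\Sph^{d-1})$ by $\Gamma_\lambda u(\omega)=2^{-1/2}\lambda^{(d-2)/4}\hat u(\sqrt\lambda\,\omega)$, where $\hat u$ is the unitary Fourier transform. Then the scattering matrix is the unitary operator
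\begin{equation}\label{smatrix}
S(\lambda)=I-2\pi i\,\Gamma_\lambda W(\lambda+i0)\Gamma_\lambda^* .
\end{equation}
Since $\Gamma_\lambda\in\Sc^2$, we have $S(\lambda)-I\in\Sc^1$.

\paragraph{Channels.} For $\rho\in\C\setminus\{0\}$ and $p'\in\R^{d-1}$, let $a(\rho,p')$ and $b(\rho,p')$ be the compressions to $L^2(Q)$ of convolution with
$$\frac{i}{2\rho}e^{i\rho|x_1|+ip'\cdot x'}\qquad\text{and}\qquad\frac{i}{2\rho}e^{i\rho x_1+ip'\cdot x'},$$
respectively. The operator $b$ has rank one. The difference $a-b$ is convolution with $1_{\{x_1<0\}}\rho^{-1}\sin(\rho x_1)e^{ip'\cdot x'}$. It is the tensor product of a rank one operator with $-J^2(I+\rho^2J^2)^{-1}$, where $J\in\Sc^2$ is the Volterra operator of integration from the right endpoint of an edge of $Q$. Hence $a-b$ is an entire $\Sc^1$-valued function of $\rho^2$.

From now on,
$$z=\mu+s^2,\qquad \rho=\sqrt{z-|p'|^2}\quad\text{with }\Im\rho\ge0.$$
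Integrals in $p'$ are taken with respect to $(2\pi)^{1-d}dp'$; for $d=1$ they mean evaluation at the single point $p'=0$. Thus $r_0(z)=\int a$.

We have $(\Im\sqrt w)^2=(|w|-\Re w)/2$, which is nonincreasing in $\Re w$. Therefore $\Im\rho\ge\Im s$ if $|p'|^2>\mu$, and $\Im\rho\le\Im s$ if $|p'|^2<\mu$. Evaluating the $p_1$-integral in \eqref{faddeev} by residues gives
\begin{equation}\label{G}
G(s)=\int_{|p'|^2<\mu}(a-b)+\int_{|p'|^2>\mu}a .
\end{equation}
The last term is the compression of the Fourier multiplier $1_{\{|p'|^2>\mu\}}(|p|^2-z)^{-1}$. So $G$ is analytic in $\C_+$. If $z\notin[0,\infty)$, then
\begin{equation}\label{B}
G(s)=r_0(z)-B(s),\qquad B(s)=\int_{|p'|^2<\mu}b\ \in\Sc^1 .
\end{equation}

\section{Removing the singularities of the determinant quotient}

Take $\Lambda>2(\mu+\|V\|_\infty)$ and put
$$U=\{z:|z|<\Lambda/2\},\qquad \Omega_\Lambda=\{s\in\C_+:\ \mu+s^2\in U\}.$$
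Let $T(z)$ be the compression of the multiplier $1_{\{|p'|^2>\Lambda\}}(|p|^2-z)^{-1}$. It is analytic in $U$ and satisfies $\|VT(z)\|<1$ there. Both $G(s)-T(z)$ and $r_0(z)-T(z)$ are trace class, so we can define
\begin{equation}\label{dets}
\begin{aligned}
D_\Lambda(s)&=\det\big((I+VT(z))^{-1}(I+VG(s))\big),\\
\Delta_\Lambda(z)&=\det\big((I+VT(z))^{-1}(I+Vr_0(z))\big).
\end{aligned}
\end{equation}
The zeros of $D_\Lambda$ in $\Omega_\Lambda$ are the exceptional points in that set. Changing $\Lambda$ multiplies $D_\Lambda$ by a nonvanishing analytic function, so their orders do not depend on $\Lambda$.

\begin{lem}\label{cont}
The function $D_\Lambda$ is analytic in $\Omega_\Lambda$. It extends analytically to a neighborhood of every $s_0\in\R$ with $\mu+s_0^2<\Lambda/2$.
\end{lem}

\begin{proof}
It suffices to prove this for the $\Sc^1$-valued function
$$G(s)-T(z)=\int_{|p'|^2<\Lambda}(a-b)+\int_{\mu<|p'|^2<\Lambda}b .$$
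The first term is entire. The second is absent for $d=1$. For $d\ge2$ it is analytic in $\C_+$, because $\Im\rho\ge\Im s$ on its domain of integration.

To continue the second term, use polar coordinates $p'=r\theta$ and substitute $\rho$ for $r$, so that $r^2=z-\rho^2$ and $r\,dr=-\rho\,d\rho$. Its convolution kernel becomes
$$\frac{i}{2(2\pi)^{d-1}}\int_{i\sqrt{\Lambda-z}}^{s}e^{i\rho x_1}(z-\rho^2)^{(d-3)/2}\int_{\Sph^{d-2}}e^{i\sqrt{z-\rho^2}\,\theta\cdot x'}\,d\theta\,d\rho .$$
As $s\to s_0$, the path converges to the broken line from $i\sqrt{\Lambda-\mu-s_0^2}$ through $0$ to $s_0$. For $\rho$ in a small simply connected neighborhood of this line and $s$ near $s_0$, we have $\Re(z-\rho^2)>0$. There the integrand is an analytic $\Sc^1$-valued function of $(s,\rho)$, being an average of rank one operators. By Cauchy's theorem the integral depends only on the endpoints, and it is analytic in $s$ near $s_0$.
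\end{proof}

The next lemma is a local form of Krein's representation of the perturbation determinant, valid in every dimension.

\begin{lem}\label{local}
There is an analytic function $g$ in $U$ such that
\begin{equation}\label{rep}
\Delta_\Lambda(z)=\exp\Big(g(z)+\int_{-\infty}^\Lambda\frac{\xi(\lambda)}{\lambda-z}\,d\lambda\Big)\qquad\big(z\in U\setminus[-\|V\|_\infty,\infty)\big).
\end{equation}
Moreover, $\xi$ is real analytic on $(0,\infty)$.
\end{lem}

\begin{proof}
The slit disc in \eqref{rep} is simply connected and $\Delta_\Lambda$ has no zeros in it. For $K\in\{r_0,T\}$ put $A_K=(I+VK)^{-1}VK'$. Then
$$(\log\Delta_\Lambda)'=\Tr(A_{r_0}-A_T).$$
Indeed, differentiating the determinant gives this expression up to the trace of a commutator of a bounded operator with a trace class operator.

By \eqref{schatten}, $K^{(j)}\in\Sc^{m/j}$ for $1\le j\le m$, locally uniformly in $z$. The derivative $A_K^{(m-1)}$ is a sum of products of bounded operators and derivatives $K^{(j_1)},\dots,K^{(j_l)}$ with $j_1+\dots+j_l=m$. By H\"older's inequality it is trace class. In particular, $\Tr A_T^{(m-1)}$ is analytic in all of $U$.

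Next, $A_{r_0}=WR_0R_01_Q$. Expand $A_{r_0}^{(m-1)}$ by the Leibniz rule. By \eqref{schatten} and H\"older's inequality, the last resolvent factor of each term may be moved to the front under the trace. This gives
\begin{align*}
\Tr A_{r_0}^{(m-1)}&=\Tr(R_0WR_0)^{(m-1)}=-(m-1)!\,\Tr(R^m-R_0^m)\\
&=m!\int\frac{\xi(\lambda)}{(\lambda-z)^{m+1}}\,d\lambda .
\end{align*}
Hence the $m$th derivative of $\log\Delta_\Lambda-\int_{-\infty}^\Lambda\xi(\lambda)(\lambda-z)^{-1}d\lambda$ extends analytically to $U$. Integrating $m$ times proves \eqref{rep}.

The function $B$ extends analytically from the first quadrant across $s>0$. By \eqref{B} and the proof of Lemma \ref{cont}, $\Delta_\Lambda$ then extends analytically from above across $(\mu,\Lambda/2)$. It does not vanish on that interval, since $I+Vr_0(\lambda+i0)$ is invertible. By \eqref{rep} the Cauchy integral extends as well, so its imaginary part $\pi\xi$ is real analytic there. Finally, $\mu>0$ can be taken arbitrarily small and $\Lambda$ arbitrarily large.
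\end{proof}

For $\lambda<\mu$ write $\kappa=\sqrt{\mu-\lambda}$. For $s\in\C_+\setminus i\R$ define
\begin{equation}\label{F}
\begin{gathered}
h(s)=\det\big(I-W(z)B(s)\big),\qquad
\Phi(s)=is\int_{-\infty}^\mu\frac{\xi(\lambda)\,d\lambda}{\kappa(\kappa^2+s^2)},\\
F(s)=h(s)e^{\Phi(s)}.
\end{gathered}
\end{equation}

\begin{prop}\label{analytic}
The function $F$ extends analytically to $\C_+$. In $\Omega_\Lambda$ it has the form $F=D_\Lambda e^{\Psi_\Lambda}$, where $\Psi_\Lambda$ is analytic. The function $\Psi_\Lambda$ is bounded near $0$ and continuous up to every real $s\ne0$ with $\mu+s^2<\Lambda/2$.
\end{prop}

\begin{proof}
By \eqref{B}, $I-WB=(I+Vr_0)^{-1}(I+VG)$, so $h=D_\Lambda/\Delta_\Lambda$. For $\lambda<\mu$ we have $\lambda-z=-(\kappa^2+s^2)$, and therefore
$$\frac{is}{\kappa(\kappa^2+s^2)}-\frac1{\lambda-z}=\frac{i}{\kappa(s+i\kappa)} .$$
The pole at $s=i\kappa$ has cancelled. By \eqref{rep}, $F=D_\Lambda e^{\Psi_\Lambda}$ with
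$$\Psi_\Lambda(s)=-g(z)+\int_{-\infty}^\mu\frac{i\,\xi(\lambda)\,d\lambda}{\kappa(s+i\kappa)}-\int_\mu^\Lambda\frac{\xi(\lambda)\,d\lambda}{\lambda-z} .$$
This is analytic in $\Omega_\Lambda$, since $z\notin[\mu,\infty)$ for $s\in\C_+$. The sets $\Omega_\Lambda$ exhaust $\C_+$, so $F$ extends to $\C_+$. Continuity at real $s\ne0$ follows from the smoothness of $\xi$ on $(0,\infty)$.

Near $s=0$, only an interval $|\lambda-\mu|<\delta^2$ with small $\delta>0$ needs attention. On it, write $\xi=\xi(\mu)+(\xi-\xi(\mu))$. The second summand is smooth and vanishes at $\mu$, so its contribution to both integrals is bounded. The first contributes
$$\xi(\mu)\Big(2\log\frac{s+i\delta}{s}-\log\frac{s^2-\delta^2}{s^2}\Big),$$
in which the two logarithmic singularities cancel.
\end{proof}

\section{Proof of the main theorem for compactly supported potentials}

We determine $|F|$ on the real axis and the behavior of $F$ at infinity.

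\begin{lem}\label{boundary}
For real $s\ne0$ we have $|F(s)|=e^{-\cE(|s|)}$.
\end{lem}

\begin{proof}
Let $s>0$ and $k=\sqrt z$. The cap defining $\Pi_s$ is parametrized by $k\omega=(\rho,p')$ with $|p'|^2<\mu$, and $k^{d-2}d\omega=dp'/\rho$. Comparing kernels gives $B(s)=2\pi i\,\Gamma_z^*\Pi_s\Gamma_z$. By \eqref{smatrix} and the identity $\det(I+XY)=\det(I+YX)$,
$$h(s)=\det\big(I+\Pi_s(S(z)-I)\Pi_s\big).$$
The number $\Phi(s)$ is purely imaginary, so the claim holds for $s>0$.

Complex conjugation of kernels takes $r_0(z)$ to $r_0(\bar z)$ and $b(\rho,p')$ to $b(-\bar\rho,-p')$. Hence $F(-\bar s)=\overline{F(s)}$, which gives the claim for $s<0$.
\end{proof}

\begin{lem}\label{infinity}
Let $c$ be the left-hand side of \eqref{sumrule}. Then $F(s)=1-ic/s+o(1/|s|)$ as $|s|\to\infty$, uniformly in $\overline{\C_+}$.
\end{lem}

\begin{proof}
For an operator $X$ in $L^2(Q)$ write $X^s=e^{-isx_1}Xe^{isx_1}$. If $|p'|^2<\mu$ and $|s|$ is large, then $\rho$ and $s$ lie in the same closed quadrant. Thus
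\begin{equation}\label{rhos}
|\rho-s|=\frac{\mu-|p'|^2}{|\rho+s|}\le\frac\mu{|s|}.
\end{equation}
It follows that $\|B(s)^s\|_1=O(1/|s|)$ and
$$\Tr\big(VB(s)^s\big)=\frac{i\beta}{2s}+O(|s|^{-3}),\qquad
\beta=\frac{\mu^{(d-1)/2}}{(4\pi)^{(d-1)/2}\Gamma(\frac{d+1}2)}\int V\,dx .$$

We claim that $\|r_0(z)^s\|\to0$. In each strip $0\le\Im s\le M$ this follows from \eqref{agmon}. Now suppose $\Im s\ge M>1$. For large $|s|$ and all $p'$ we have $\Im\rho\ge\Im s-1$: for $|p'|^2\ge\mu$ by Section 2, and otherwise by \eqref{rhos}. So the kernel $(2\rho)^{-1}e^{i\rho|x_1|-isx_1}$ is bounded by $C/(M-1)$ for bounded $x_1$, uniformly in $p'$. The Fourier transform in $x'$ then gives $\|r_0(z)^s\|\le C/(M-1)$. Since $M$ is arbitrary, the claim follows.

Consequently $W(z)^s\to V$ in norm, and
$$h(s)=\det(I-W^sB^s)=1-\frac{i\beta}{2s}+o(1/|s|).$$
Also $\Phi(s)=(i/s)\int_{-\infty}^\mu\xi\kappa^{-1}d\lambda+O(|s|^{-3})$, because $\kappa$ is bounded on the support of $\xi$. A beta integral gives $\int_0^\mu\xi_B\kappa^{-1}d\lambda=\beta/2$, and the lemma follows.
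\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{infinity}, $F\to1$ at infinity. By Lemma \ref{cont} and Proposition \ref{analytic}, on any bounded part of $\overline{\C_+}$ the modulus $|F|$ is comparable to $|D_\Lambda|$ for a large $\Lambda$, and $D_\Lambda$ is analytic up to and across the real axis. So there are finitely many zeros $s_j\in\C_+$, which are the exceptional points, and finitely many real zeros $r_l$. With multiplicities counted,
$$\log|F(s)|-\sum_j\log\Big|\frac{s-s_j}{s-\bar s_j}\Big|-\sum_l\log\Big|\frac{s-r_l}{s+i}\Big|$$
is a bounded harmonic function in $\C_+$. It is therefore the Poisson integral of its boundary values, as is each term of the last sum. Lemma \ref{boundary} now gives, for large $\tau>0$,
$$-\log|F(i\tau)|=\sum_j\log\Big|\frac{i\tau-\bar s_j}{i\tau-s_j}\Big|+\frac2\pi\int_0^\infty\frac{\tau\,\cE(s)}{s^2+\tau^2}\,ds .$$
Multiply by $\tau$ and let $\tau\to\infty$. The left side tends to $c$ by Lemma \ref{infinity}, and the sum tends to $2\sum_j\Im s_j$. Since $\cE\ge0$, monotone convergence applies to the integral. This proves \eqref{sumrule}.

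For strict positivity, put $Y=\Pi_sS^*(I-\Pi_s)S\Pi_s$, where $S=S(\mu+s^2)$. Then $0\le Y\le I$, and by unitarity
\begin{equation}\label{HS}
\cE(s)=-\tfrac12\Tr\log(I-Y)\ge\tfrac12\|(I-\Pi_s)S\Pi_s\|_2^2 .
\end{equation}
Suppose that $d\ge2$ and $c=0$. Then for almost every $\lambda>\mu$ the kernel of $S(\lambda)-I$ vanishes on an open subset of $\Sph^{d-1}\times\Sph^{d-1}$. By \eqref{smatrix} this kernel is real analytic, so it vanishes identically. By \eqref{agmon}, $W(\lambda+i0)\to V$ in norm as $\lambda\to\infty$. Choosing $\omega,\omega'$ with $\sqrt\lambda(\omega'-\omega)=q$ gives $\hat V(q)=0$ for every $q$.
\end{proof}

\section{Proof of the main theorem for square-integrable potentials}

Let $(\mathsf b_u)_{0\le u\le t}$ be the Brownian bridge from $0$ to $0$ associated with $e^{t\Delta}$. Put
$$X_V(x)=\int_0^tV(x+\mathsf b_u)\,du,\qquad
\Theta_V(t)=(4\pi t)^{-d/2}\int_{\R^d}\Ex\,\phi(X_V(x))\,dx .$$

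\begin{lem}\label{compact}
Let $V$ have compact support, and define
$$\eta(\mu)=\frac1{\sqrt\pi}\int_{-\infty}^\mu\frac{\xi_B(\lambda)-\xi(\lambda)}{\sqrt{\mu-\lambda}}\,d\lambda .$$
Then $\eta\ge0$ almost everywhere. For $f\in C_c^\infty(\R)$ the operator $R_{2,f}(V)$ is trace class, and
\begin{equation}\label{cpt}
\Tr R_{2,f}(V)=\int\cD^{3/2}f(\mu)\,\eta(\mu)\,d\mu .
\end{equation}
For $t>0$,
\begin{equation}\label{heat}
\Theta_V(t)=t\int e^{-t\lambda}(\xi_B-\xi)\,d\lambda=t^{3/2}\int e^{-t\mu}\eta(\mu)\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
For $\mu>0$, nonnegativity is Theorem \ref{main}. For $\mu<0$ it holds because $\xi\le0=\xi_B$ on $(-\infty,0)$.

Let $\partial f$ denote the derivative of $f(H_0+\epsilon V)$ at $\epsilon=0$. Choose $\chi\in C_c^\infty(\R)$ equal to $1$ near the support of $f$. Then $\partial f=(\partial f)\chi(H_0)+f(H_0)\partial\chi$. The operators $V\chi(H_0)$ and $f(H_0)V$ are trace class by \eqref{schatten}. Duhamel's formula, applied to the Fourier representations of $f$ and $\chi$, shows that $\partial f\in\Sc^1$ and
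$$\Tr\partial f=\Tr\big(Vf'(H_0)\big)=\int f'\xi_B\,d\lambda .$$
Thus $\Tr R_{2,f}(V)=\int f'(\xi-\xi_B)\,d\lambda$. Now \eqref{cpt} follows from Fubini's theorem and $\int_\lambda^\nu((\nu-\mu)(\mu-\lambda))^{-1/2}d\mu=\pi$.

The trace class operator $e^{-tH}-e^{-tH_0}$ has a continuous kernel. By the Feynman--Kac formula \cite{SimFI}, its trace is $(4\pi t)^{-d/2}\int\Ex(e^{-X_V}-1)\,dx$. Since $\int X_V\,dx=t\int V\,dx$, formula \eqref{krein} gives the first equality in \eqref{heat}. The second is the Laplace transform of a convolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For every path, $\|X_V\|_{L^2(dx)}\le t\|V\|_2$ and $|X_V|\le t\|V\|_\infty$. On bounded sets, $|\phi(x)-\phi(y)|\le C(|x|+|y|)|x-y|$. Hence $\Theta_V(t)$ is finite and $\Theta_{V_r}(t)\to\Theta_V(t)$ for every $t>0$.

Let $\sigma_r$ be the measure whose density is given by Lemma \ref{compact} for $V_r$. These measures are positive and supported in $[-\|V\|_\infty,\infty)$, and their Laplace transforms converge. By the continuity theorem \cite[XIII.1]{Fel}, they converge vaguely to a positive measure $\sigma$ with
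\begin{equation}\label{Lsigma}
\int e^{-t\mu}\,d\sigma(\mu)=t^{-3/2}\Theta_V(t).
\end{equation}
For $f\in C_c^\infty(\R)$, the function $\cD^{3/2}f$ is continuous and vanishes near $+\infty$. So \eqref{cpt} implies \eqref{tf}.

For uniqueness, take $\varphi\in C_c^\infty(\R)$ and let $f(\lambda)=\Gamma(3/2)^{-1}\int_\lambda^\infty(\mu-\lambda)^{1/2}\varphi(\mu)\,d\mu$, cut off smoothly to the left of $-\|V\|_\infty-1$. Then $\cD^{3/2}f=\varphi$ on $[-\|V\|_\infty,\infty)$, so \eqref{tf} determines $\int\varphi\,d\sigma$.

The assertions for compactly supported $V$ are contained in Lemma \ref{compact}. Let $d\le3$, and let $\tilde f$ be a compactly supported almost analytic extension of $f$. The Helffer--Sj\"ostrand formula gives
$$R_{2,f}(V)=\frac1\pi\int_\C\bar\partial\tilde f(\zeta)\,R_0(\zeta)VR(\zeta)VR_0(\zeta)\,d^2\zeta .$$
For bounded $\zeta$ we have $\|VR_0(\zeta)\|_2\le C\|V\|_2/|\Im\zeta|$, so $R_{2,f}(V)\in\Sc^1$. Since $V_r\to V$ in $L^2$ and the resolvents converge strongly, dominated convergence gives $R_{2,f}(V_r)\to R_{2,f}(V)$ in $\Sc^1$.

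By Jensen's inequality, $\phi(X_V(x))\le t^{-1}\int_0^t\phi(tV(x+\mathsf b_u))\,du$. Together with \eqref{Lsigma}, this proves \eqref{laplace}.

Finally, $X_V/t$ is uniformly bounded. As $t\to0$, the mean square of $X_V/t-V$, taken over $x$ and the path, tends to zero by continuity of translations in $L^2$. Hence
\begin{equation}\label{small}
\lim_{t\to0}t^{d/2-2}\Theta_V(t)=\tfrac12(4\pi)^{-d/2}\|V\|_2^2 .
\end{equation}
Karamata's Tauberian theorem \cite[XIII.5]{Fel} applies to the positive measure $\sigma$, and \eqref{Lsigma} and \eqref{small} give \eqref{planch}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bessel}]
Since $\phi(tV)\le\frac12t^2V^2e^{t\|V_-\|_\infty}$, \eqref{laplace} bounds $\int e^{-t\mu}\eta(\mu)\,d\mu$ by an expression of the required form. The estimate for the exceptional points then follows from \eqref{sumrule}.

For $\lambda=k^2$ and $|s|<k$, let $\Pi$ be the projection onto the cap $\{k\omega\cdot\gamma>s\}$. Put
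$$C_\lambda(\gamma,s)=\|(I-\Pi)S(\lambda)\Pi\|_2^2=\iint_{k\omega'\cdot\gamma<s<k\omega\cdot\gamma}|a_\lambda(\omega',\omega)|^2\,d\omega\,d\omega' .$$
As $S$ is unitary and $S-I\in\Sc^1$, we have $\|(I-\Pi)S\Pi\|_2=\|\Pi S(I-\Pi)\|_2$. Thus $C_\lambda(-\gamma,-s)=C_\lambda(\gamma,s)$. Let $\langle\cdot\rangle$ denote the average over $\gamma\in\Sph^{d-1}$, and let $m_d=\langle|\gamma\cdot e|\rangle$ for a unit vector $e$. Then
\begin{align*}
\Big\langle\int_0^kC_\lambda(\gamma,s)\,ds\Big\rangle
&=\frac12\Big\langle\int_{-k}^kC_\lambda(\gamma,s)\,ds\Big\rangle\\
&=\frac{m_dk}4\iint|\omega-\omega'|\,|a_\lambda(\omega',\omega)|^2\,d\omega\,d\omega' .
\end{align*}
By \eqref{sumrule} and \eqref{HS}, $\pi^{3/2}\eta(\mu)\ge\int_0^\infty C_{\mu+s^2}(\gamma,s)\,ds$ for every $\mu>0$ and every $\gamma$. Multiply by $e^{-t\mu}$ and integrate over $\mu>0$. On the right, substitute $\lambda=\mu+s^2$ and use $e^{-t\mu}\ge e^{-t\lambda}$. Averaging over $\gamma$ completes the proof.
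\end{proof}

\section{Sharpness of the order in low dimensions}\label{sharp}

By \eqref{Lsigma}, $t^{-3/2}\Theta_V(t)$ is the Laplace transform of a positive measure on a half-line. A positive spectral shift measure of order $\alpha$ corresponds to the same property of $t^{-\alpha}\Theta_V(t)$. By \eqref{heat}, the case $\alpha=1$ means $\xi\le\xi_B$.

\begin{prop}
\begin{enumerate}[(i)]
\item Let $d=1$, $0\ne V\in L^2\cap L^\infty$ and $\alpha<3/2$. Then $t^{-\alpha}\Theta_V(t)$ is not the Laplace transform of a positive measure on a half-line $[c,\infty)$.
\item Let $d=2$. There are a compactly supported $V$ and $\lambda>0$ with $\xi(\lambda)>\xi_B(\lambda)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By \eqref{small}, $t^{-\alpha}\Theta_V(t)\to0$ as $t\to0$. The measure would have total mass zero, whereas $\Theta_V(t)>0$ for small $t$.

(ii) Suppose that $\xi\le\xi_B$ for all compactly supported $V$. Let $\mathcal Q$ be the vertex set of a regular hexagon inscribed in the unit circle, and let $P(x)=\sum_{q\in\mathcal Q}e^{iq\cdot x}$. This potential is real and periodic, with mean zero. For $|\epsilon|\le1/6$ put $H_\epsilon=H_0+\epsilon P$, so that $H_\epsilon\ge-1$. Let $N_\epsilon$ be its integrated density of states, and let $\tau$ be the trace per unit area. By the Feynman--Kac formula,
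$$\lim_{r\to\infty}\frac{\Theta_{\epsilon P_r}(t)}{\pi r^2}=\tau\big(e^{-tH_\epsilon}-e^{-tH_0}\big)=t\int e^{-t\lambda}\big(N_\epsilon(\lambda)-N_0(\lambda)\big)\,d\lambda .$$
Our assumption, \eqref{heat} and the continuity theorem give $N_\epsilon\ge N_0$ almost everywhere. Consequently,
\begin{equation}\label{mono}
\tau\big(f(H_\epsilon)-f(H_0)\big)\ge0
\end{equation}
for every $f\in C_c^\infty(\R)$ that is nonincreasing on $[-1,\infty)$.

The Bloch fibres of $H_\epsilon$ have Hilbert--Schmidt resolvents. Inserting the fourth-order resolvent expansion into the Helffer--Sj\"ostrand formula shows that the left side of \eqref{mono} equals $\sum_{n=1}^3\epsilon^n\tau_n/n+O(\epsilon^4)$, where
$$\tau_n=\sum_{\substack{q_1,\dots,q_n\in\mathcal Q\\ q_1+\dots+q_n=0}}\int_{\R^2}(f')^{[n-1]}\big(|p+k_1|^2,\dots,|p+k_n|^2\big)\frac{dp}{(2\pi)^2} .$$
Here $k_j=q_1+\dots+q_j$, and the superscript denotes a divided difference. Clearly $\tau_1=0$. For $n=2,3$ there are $6$ and $12$ terms, respectively, and $|k_i-k_j|=1$ for $i\ne j$.

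Write the divided difference as an integral of $f^{(n)}$ over the simplex $\Sigma_n=\{u_j\ge0,\ \sum u_j=1\}$, and complete the square in $p$. Each term becomes
$$-\frac1{4\pi}\int_{\Sigma_n}f^{(n-1)}(v_n(u))\,du,\qquad v_n(u)=\sum_{i<j}u_iu_j .$$
We have $0\le v_2\le1/4$. Also $v_3=\frac13-\frac12|u-u^0|^2$, where $u^0$ is the barycenter, and $v_3=1/4$ on the inscribed circle of $\Sigma_3$. So the distribution of $v_3$ has a constant density $c_0>0$ on $(1/4,1/3)$.

Choose $f$ nonincreasing on $[-1,\infty)$, constant on $[-1,1/4]$, and with $f'(1/3)<0$. Then $\tau_2=0$ and $\tau_3=-3c_0f'(1/3)/\pi>0$. This contradicts \eqref{mono} for small $\epsilon<0$. Hence $\xi>\xi_B$ somewhere for some $V$, necessarily at a positive energy.
\end{proof}

\end{document}
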